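\documentclass[11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm, right=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{On ternary sumsets in the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $\eps>0$ and all large $x$, the sum of any three sets of at least $x^\eps$ integers in $[0,x]$ contains a composite number. Hence, if $A+B+C$ consists of primes, then
$$
\min\{A(x),B(x),C(x)\}\le x^{o(1)}.
$$
The previous bound, due to Shao, was $x^{1/3-c}$ for a small $c>0$.

This follows from a uniformity theorem for arbitrary sets: if $A\subseteq[0,x]$ and $x^\eps\le Q\le x^{-\eps}|A|$, then every nontrivial Fourier coefficient of $A$ modulo $p$ is $o(|A|)$, for all but $Q^{1-c(\eps)}$ primes $p\in[Q,2Q]$. The proofs use an approximate duality lemma in cyclic groups, a matrix-valued large sieve, and the determinant method.
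\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{sec:intro}

Let $\PP$ be the set of primes and $\N$ the set of nonnegative integers, and put $A(x):=|A\cap[0,x]|$ for $A\subseteq\N$. Ostmann's inverse Goldbach problem asks whether a sumset $A+B$, with $|A|,|B|\ge2$, can agree with $\PP$ from some point on. Elsholtz \cite{Els} ruled this out for three summands, and Leonetti \cite{Leo} showed that such a ternary sumset differs from $\PP$ in $\gg(x/\log x)^{2/3}$ integers up to $x$. A negative answer for two summands is claimed in a recent preprint of OpenAI \cite{OpenAI}, which is not used here.

Behind these questions lies the expectation that $\PP$ does not even \emph{contain} a sumset with large summands. Green and Harper \cite[Conjecture 1.9]{GH} conjectured that $A+B$ contains a composite number whenever $A,B\subseteq[1,x]$ have at least $x^\eps$ elements and $x$ is large in terms of $\eps$. For three summands, Pomerance, S\'ark\"ozy, and Stewart \cite[Theorem 3]{PSS} deduced from Gallagher's larger sieve that $A+B+C\subseteq\PP$ forces $\min\{A(x),B(x),C(x)\}\le x^{1/3+o(1)}$. Shao \cite[Theorem 1.3]{Shao} improved this to
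\begin{equation}\label{eq:shao}
\min\{A(x),B(x),C(x)\}\ll x^{1/3-c}
\end{equation}
for a small constant $c>0$.

Our first result proves the ternary form of the conjecture of Green and Harper.

\begin{thm}\label{thm:ternary}
Fix $\eps>0$ and an integer $k\ge2$. If $x$ is sufficiently large and $A,B,C\subseteq\N\cap[0,x]$ have at least $x^\eps$ elements each, then $A+B+C$ contains a positive integer with at least $k$ distinct prime factors. In particular, if $A,B,C\subseteq\N$ satisfy $A+B+C\subseteq\PP$, then
$$
\min\{A(x),B(x),C(x)\}\le x^{o(1)}\quad\text{as }x\to\infty.
$$
\end{thm}

No such bound should hold for the sumset itself: under the prime-tuples conjecture, Croot and Elsholtz \cite{CE} constructed nontrivial ternary sumsets in $\PP$ with $\gg x/(\log x)^3$ elements up to $x$.

Theorem \ref{thm:ternary} comes from a statement about arbitrary sets of integers. Write $e(t):=\exp(2\pi it)$ and, for a finite nonempty set $A\subseteq\Z$ and a prime $p$, define
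$$
\widehat A(\theta):=\frac1{|A|}\sum_{a\in A}e(a\theta)
\qquad\text{and}\qquad
\Gamma_A(p):=\max_{1\le r<p}\bigl|\widehat A(r/p)\bigr|.
$$

\begin{thm}\label{thm:fourier}
For every $\eps\in(0,1)$ there exists $c>0$ with the following property. Let $\delta>0$, let $x$ be sufficiently large in terms of $\eps$ and $\delta$, and suppose that $A\subseteq\N\cap[0,x]$ and $x^\eps\le Q\le x^{-\eps}|A|$. Then
$$
|\{p\in\PP\cap[Q,2Q]:\Gamma_A(p)>\delta\}|\le Q^{1-c}.
$$
\end{thm}

The large sieve gives the bound $O((x+Q^2)/(\delta^2|A|))$, which is trivial for every $Q$ once $|A|\le\sqrt x$. The upper limit on $Q$ is sharp up to the factor $x^{-\eps}$, since an interval $A$ has $\Gamma_A(p)\gg1$ for all $p\ge2|A|$. Note also that the analogous statement in $\mathbb F_2[t]$ is false, because the polynomials $f^2+f$ have trace zero modulo every irreducible polynomial.

It follows that ternary sums are equidistributed modulo almost all primes.

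\begin{cor}\label{cor:equi}
Fix $\eps,\delta\in(0,1)$ and let $A,B,C\subseteq\N\cap[0,x]$ have at least $x^\eps$ elements each. Let $\mathcal E$ be the set of primes $p\le x^\eps$ such that
$$
\max_{m\in\Z}\left|\frac{|\{(a,b,c)\in A\times B\times C:a+b+c\equiv m\bmod p\}|}{|A||B||C|}-\frac1p\right|>\frac\delta p.
$$
Then $\sum_{p\in\mathcal E}(\log p)/p=o(\log x)$ as $x\to\infty$, uniformly in $A,B,C$.
\end{cor}

A second consequence concerns the inverse large sieve problem. Green and Harper \cite[Theorem 1.3]{GH} proved that a subset of $[1,x]$ which lies, modulo each prime $p\le\sqrt x$, in an arithmetic progression of length $(1-\delta)p$ has $O(x^{1/2-c(\delta)})$ elements. A variant for shorter progressions is the basis of \eqref{eq:shao}, see \cite[Theorem 1.4]{Shao}. For intervals, much stronger bounds are given in \cite[Theorem 1.2]{GH}. We show that the correct exponent for arbitrary progressions is $0$.

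\begin{cor}\label{cor:progr}
Fix $\delta\in(0,1)$ and let $A\subseteq\N\cap[0,x]$. Suppose that, for every prime $p\le\sqrt x$, the set $A\bmod p$ lies in an arithmetic progression of $\Z/p\Z$ with at most $(1-\delta)p$ terms. Then $|A|\le x^{o(1)}$ as $x\to\infty$.
\end{cor}

The proof of Theorem \ref{thm:fourier} has two parts. The first is combinatorial: many of the frequencies at which $\widehat A$ is large lie near a single generalized arithmetic progression, whose rank is a small multiple of $\log x$. The second is the following Diophantine result, in which the saving does not depend on the rank.

\begin{thm}\label{thm:fractions}
For every $\eps\in(0,1)$ there exists $\sigma>0$ such that the following holds for all sufficiently large $M$. Let $Q\ge M^\eps$, $H\ge1$, and $d\in\N$ satisfy
$$
d\le\sigma\log M\qquad\text{and}\qquad QH^d\le M^{1-\eps},
$$
and let $\beta_0,\ldots,\beta_d\in\R$. Then there are at most $QM^{-\sigma}$ primes $p\in[Q,2Q]$ for which
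\begin{equation}\label{eq:near}
\left|\frac rp-\beta_0-c_1\beta_1-\cdots-c_d\beta_d\right|\le\frac1M
\end{equation}
has a solution in integers with $p\nmid r$ and $|c_1|,\ldots,|c_d|\le H$.
\end{thm}

Our argument passes to subsequences, so it gives no explicit rate for the terms $o(1)$. It also does not settle the binary conjecture of Green and Harper; indeed, the squares show that Corollary \ref{cor:equi} fails for two summands.

Section \ref{sec:ternary} derives Theorem \ref{thm:ternary} and the corollaries from Theorem \ref{thm:fourier}. Section \ref{sec:fourier} derives the latter from Theorem \ref{thm:fractions}, which is proved in Section \ref{sec:fractions}.

\section{Proof of Theorem \ref{thm:ternary} and Corollaries \ref{cor:equi} and \ref{cor:progr}}\label{sec:ternary}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
Fix $\eta\in(0,\eps/2)$ and give each prime $p\le x^\eps$ the weight $(\log p)/p$. Define
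$$
\kappa_B(p):=\sum_{r=0}^{p-1}|\widehat B(r/p)|^2=\frac{p}{|B|^2}\,|\{(b,b')\in B^2:p\mid b-b'\}|,
$$
and define $\kappa_C(p)$ likewise. As in the larger sieve \cite{Gal}, summing first over $p$ gives
$$
\sum_{p\le x^\eps}\kappa_B(p)\frac{\log p}p\le\log x+\frac1{|B|}\sum_{p\le x^\eps}\log p\le\log x+O(1).
$$
Hence the primes with $\max\{\kappa_B(p),\kappa_C(p)\}>1/\eta$ have total weight at most $2\eta\log x+O(1)$. By Mertens' estimate, so do the primes outside $[x^\eta,x^{\eps-\eta}]$. By Theorem \ref{thm:fourier}, applied on dyadic intervals, the primes in this range with $\Gamma_A(p)>\delta\eta$ have total weight $o(1)$. Every other prime $p\le x^\eps$ satisfies
$$
\sum_{r=1}^{p-1}\bigl|\widehat A(r/p)\widehat B(r/p)\widehat C(r/p)\bigr|\le\Gamma_A(p)\sqrt{\kappa_B(p)\kappa_C(p)}\le\delta,
$$
so it lies outside $\mathcal E$ by Fourier inversion. Thus $\mathcal E$ has weight at most $4\eta\log x+O(1)$, and $\eta$ is arbitrary.
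\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ternary}]
Decreasing $\eps$, we may suppose that $\eps<1$ and $0\notin A$. Apply Corollary \ref{cor:equi} with $\delta=1/2$, and put $\eta:=\eps\exp(-2k)$. On average over $A\times B\times C$, the number of distinct prime factors of $a+b+c$ is at least
$$
\sum_{\substack{x^\eta<p\le x^\eps\\ p\notin\mathcal E}}\frac1{2p}=\frac12\log\frac\eps\eta+o(1)=k+o(1).
$$
This exceeds $k-1$ for large $x$, which proves the first assertion. The second follows by intersecting the three sets with $[0,x]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:progr}]
Suppose that $|A|>x^\eps$ for a fixed $\eps\in(0,1)$, and let $p\le\sqrt x$. Then $A\bmod p$ misses a progression with at least $\delta p$ terms. Hence it misses a set $I+I'$, where $I,I'\subseteq\Z/p\Z$ and $|I|=|I'|\ge\delta p/2$. By orthogonality,
$$
\sum_{r=0}^{p-1}\widehat A(r/p)\,\widehat I(-r/p)\,\widehat{I'}(-r/p)=0.
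$$
Isolating $r=0$ and using the Cauchy--Schwarz inequality and Parseval's identity, we get $1\le\Gamma_A(p)\,p/|I|$. So $\Gamma_A(p)\ge\delta/2$ for all $p\le\sqrt x$. For large $x$, this contradicts Theorem \ref{thm:fourier} with $Q=x^{\eps/3}$.
\end{proof}

\section{Proof of Theorem \ref{thm:fourier}}\label{sec:fourier}

The main step is Lemma \ref{lem:duality} below, an \emph{approximate duality} statement in the sense of Ben-Sasson and Zewi \cite{BZ}. In $\mathbb F_2^n$, results of this kind follow from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao \cite{GGMT}, see \cite{BLR}. We need a version for cyclic groups, and we prove it directly. The comparison of an extremal pair with its sums and fibres is modelled on \cite{GGMT} and on Lieb's tensorization argument \cite{Lieb}.

In this section, $G:=\Z/M\Z$ and $n:=\log M$. Norms and convolutions refer to counting measure. For nonempty $X,Y,S\subseteq G$, let $\mu_X$ be the uniform probability measure on $X$, and define
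$$
\widehat\mu_X(y):=\E_{u\in X}\,e(uy/M),\qquad
D(X,Y):=\bigl|\E_{y\in Y}\,\widehat\mu_X(y)\bigr|,\qquad
\rho_S:=\mu_S*\mu_{-S}.
$$
Note that $D(X,Y)=D(Y,X)$. We write $S_k$ for the $k$-fold sumset of $S-S$. In Lemmas \ref{lem:regular} and \ref{lem:extremal}, $M$ runs through an increasing sequence, all sets depend on $M$, and \emph{fixed} means independent of $M$.

We use the weighted Balog--Szemer\'edi--Gowers lemma in the following form.

\begin{lem}\label{lem:BSG}
There is an absolute constant $C_1$ with the following property. Let $K\ge2$ and let $\lambda$ be a symmetric probability measure on $G$ such that $\|\lambda*\lambda\|_2\ge\|\lambda\|_2/K$. Then there exists $V\subseteq G$ with
$$
\lambda(V)\ge K^{-C_1}\qquad\text{and}\qquad |V_k|\le K^{C_1k}\|\lambda\|_2^{-2}\ \text{ for all }k\ge1.
$$
\end{lem}

\begin{proof}
By the weighted lemma in \cite[Chapter 4]{Tao}, there is a $K^{O(1)}$-approximate subgroup of size at most $K^{O(1)}\|\lambda\|_2^{-2}$ having a translate $V$ with $\lambda(V)\ge K^{-O(1)}$.
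\end{proof}

\begin{lem}\label{lem:regular}
Fix $\tau\in(0,1)$ and let $S\subseteq G$ be nonempty. After passing to a subsequence and replacing $S$ by a subset of size $M^{-o(1)}|S|$, there are fixed $\beta\in[0,1]$ and $J\ge1$ such that
\begin{equation}\label{eq:regular}
|S_k|\le M^{\beta+o(1)}\ \text{ for each fixed }k,\qquad\text{and}\qquad\|\rho_S^{*J}\|_\infty\le M^{-\beta+\tau^2}.
\end{equation}
\end{lem}

\begin{proof}
The first condition holds with $\beta=1$. Suppose that it holds for some $\beta$. If, for some fixed $J$, the second condition holds for infinitely many $M$, we are done. Otherwise $\beta>\tau^2$, and there are integers $L=L(M)\to\infty$ such that the second condition fails for $J=2^L$.

The numbers $\|\rho_S^{*2^i}\|_2$ lie in $[M^{-1/2},1]$. Hence, for some $i<L$, the measure $\lambda:=\rho_S^{*2^i}$ satisfies $\|\lambda*\lambda\|_2\ge M^{-1/L}\|\lambda\|_2$. Moreover,
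$$
\|\lambda\|_2^2=\|\lambda*\lambda\|_\infty\ge\|\rho_S^{*2^L}\|_\infty>M^{-\beta+\tau^2}.
$$
Lemma \ref{lem:BSG} gives a set $V$ with $\lambda(V)\ge M^{-o(1)}$ and $|V_k|\le M^{\beta-\tau^2+o(1)}$ for each fixed $k$. As $\lambda$ is an average of translates of $\mu_S$, some translate of $V$ contains $M^{-o(1)}|S|$ elements of $S$. Replace $S$ by the set of these elements, and $\beta$ by $\beta-\tau^2$. This can happen at most $\tau^{-2}$ times.
\end{proof}

The next lemma produces a correlated pair $(X,Y)$ in which almost all differences of $Y$ are popular. It is essential that $\delta_1$ does not depend on $\kappa$.

\begin{lem}\label{lem:extremal}
Fix $\delta,\tau\in(0,1)$. Let $A,S\subseteq G$ be nonempty sets such that \eqref{eq:regular} holds and $|\widehat\mu_A(y)|\ge\delta$ for all $y\in S$. After passing to a subsequence, there is a fixed $\delta_1>0$ with the following property. For each fixed $\kappa\in(0,1)$ there is a fixed $k$ such that, for all large $M$, some sets $X\subseteq G$ and $Y\subseteq S_k$ satisfy
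\begin{equation}\label{eq:sizes}
|X|\ge M^{-4\tau}|A|,\qquad |Y|\ge M^{\beta-4\tau},\qquad D(X,Y)\ge\delta_1,
\end{equation}
and
\begin{equation}\label{eq:popular}
|Y\cap(Y-y+y')|\ge M^{-\kappa}|Y|\quad\text{for all but at most $\kappa|Y|^2$ pairs }(y,y')\in Y^2.
\end{equation}
\end{lem}

\begin{proof}
We first find one good pair. Since
$$
\E_{u,u'\in A}\,\widehat\mu_S(u-u')=\E_{y\in S}|\widehat\mu_A(y)|^2\ge\delta^2,
$$
Jensen's inequality gives
$$
\sum_{y\in G}\rho_S^{*J}(y)|\widehat\mu_A(y)|^2=\E_{u,u'\in A}|\widehat\mu_S(u-u')|^{2J}\ge\delta^{4J}.
$$
Hence the set of $y\in S_J$ with $|\widehat\mu_A(y)|^2\ge\delta^{4J}/2$ has $\rho_S^{*J}$-measure at least $\delta^{4J}/2$. Split it according to the quadrant containing $\widehat\mu_A(y)$. By \eqref{eq:regular}, one of the four parts, say $Y_0$, satisfies
\begin{equation}\label{eq:initial}
|Y_0|\ge\tfrac18\delta^{4J}M^{\beta-\tau^2}\qquad\text{and}\qquad D(A,Y_0)\ge\delta_0:=\tfrac12\delta^{2J}.
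\end{equation}

Put $a:=\tau^{-1}\log(2/\delta_0)\ge1$. For $b\ge0$, define
$$
\Psi_b(X,Y):=D(X,Y)\,|X|^{a/n}|Y|^{b/n}
\qquad\text{and}\qquad
C_{k,M}(b):=\max_{X\subseteq G,\ Y\subseteq S_k}\Psi_b(X,Y),
$$
where the sets are nonempty. Then $1\le C_{k,M}(b)\le\exp(a+b)$, and $\log C_{k,M}$ is a convex $1$-Lipschitz function of $b$. Passing to a subsequence, we may suppose that $C_{k,M}(b)$ tends to a limit $C_k(b)$ for all $k$ and $b$. Set $C(b):=\sup_kC_k(b)$. Since $\log C$ is finite and convex, we can fix a point $b\in(a/\tau,2a/\tau)$ at which it is differentiable. Define $\delta_1:=\exp(-a-b)$.

Now fix $\kappa$. We have $C(b+t)C(b-t)=C(b)^2(1+o(t))$ as $t\to0$. So we can fix $t\in(0,1/2)$, and then $k\ge J$, such that
\begin{equation}\label{eq:tk}
C_k(b)^2>(1-\kappa^2t)\,C(b+t)\,C(b-t).
\end{equation}
Let $(X,Y)$ attain the maximum $C_{k,M}(b)$. Then $D(X,Y)\ge\delta_1$, because $\Psi_b(X,Y)\ge1$. Also $\Psi_b(X,Y)\ge\Psi_b(A,Y_0)$, so \eqref{eq:initial} gives, for large $M$,
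$$
a\log|X|+b\log|Y|\ge a\log|A|+b(\beta-\tau^2)n-a\tau n.
$$
Inserting $\log|Y|\le(\beta+o(1))n$ and $b\le2a/\tau$, we get $|X|\ge M^{-3\tau-o(1)}|A|$. Inserting instead $\log|X|\le n$ and $a\le b\tau$, we get $|Y|\ge M^{\beta-3\tau}$. This proves \eqref{eq:sizes}.

To prove \eqref{eq:popular}, we turn the definition of $C$ into pointwise bounds. Fix $b'\ge0$ and $k'\ge1$. We claim that, for every nonempty $X'\subseteq G$ and every probability measure $\omega$ on $S_{k'}$,
\begin{equation}\label{eq:point1}
|\widehat\mu_{X'}(w)|\le(1+n^{-1/2})\,C_{k',M}(b')\,|X'|^{-a/n}\,\omega(w)^{b'/n}
\end{equation}
for all $w$ outside a set of $\omega$-measure $O(1/n)$, uniformly in $X'$ and $\omega$. The points with $\omega(w)<M^{-2}$ have total measure at most $1/M$. Divide the other points violating \eqref{eq:point1} into $O(n^2)$ classes, on each of which $\omega$ varies by a factor at most $2$ and the argument of $\widehat\mu_{X'}$ varies by at most $1/n$. If a class $Y'$ had $\omega(Y')\ge n^{-3}$, then $\omega(w)\ge(2n^3|Y'|)^{-1}$ for all $w\in Y'$, and hence
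$$
\Psi_{b'}(X',Y')\ge(1+n^{-1/2})\cos(1/n)\,(2n^3)^{-b'/n}\,C_{k',M}(b').
$$
For large $M$ this exceeds $C_{k',M}(b')$, which is impossible. The claim follows. In the same way, for every nonempty $Y'\subseteq S_{k'}$ and every probability measure $\omega$ on $G$,
\begin{equation}\label{eq:point2}
|\widehat\mu_{Y'}(s)|\le(1+n^{-1/2})\,C_{k',M}(b')\,|Y'|^{-b'/n}\,\omega(s)^{a/n}
\end{equation}
for all $s$ outside a set of $\omega$-measure $O(1/n)$.

Choose $u,u'\in X$ and $y,y'\in Y$ uniformly and independently, and put
$$
s:=u+u',\qquad w:=y-y',\qquad X^s:=X\cap(s-X),\qquad Y^w:=Y\cap(Y-w).
$$
Then $s$ and $w$ are independent, with laws $|X^s|/|X|^2$ and $|Y^w|/|Y|^2$, and $w\in S_{2k}$. Given $s$ and $w$, the pair $(u,y')$ is uniform on $X^s\times Y^w$. Since $uy+u'y'=uw+sy'$, we have
$$
D(X,Y)^2=\bigl|\E_{s,w}\,\widehat\mu_{X^s}(w)\,\widehat\mu_{Y^w}(s)\bigr|.
$$
For each $s$, apply \eqref{eq:point1} to $X^s$ and the law of $w$, with $b'=b+t$. For each $w$, apply \eqref{eq:point2} to $Y^w$ and the law of $s$, with $b'=b-t$. With probability $1-o(1)$, we obtain both
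\begin{align*}
|\widehat\mu_{X^s}(w)|&\le(1+o(1))\,C(b+t)\,|X^s|^{-a/n}\bigl(|Y^w|/|Y|^2\bigr)^{(b+t)/n},\\
|\widehat\mu_{Y^w}(s)|&\le(1+o(1))\,C(b-t)\,|Y^w|^{-(b-t)/n}\bigl(|X^s|/|X|^2\bigr)^{a/n}.
\end{align*}
Multiply these bounds and take expectations. As $|X|^{a/n}|Y|^{b/n}$ is bounded, the result is
$$
C_{k,M}(b)^2=\Psi_b(X,Y)^2\le C(b+t)\,C(b-t)\,\E_w\bigl(|Y^w|/|Y|\bigr)^{2t/n}+o(1).
$$
By \eqref{eq:tk}, the last expectation is at least $1-\kappa^2t$ for large $M$. The quantity being averaged is at most $1$, and it is at most $\exp(-2\kappa t)\le1-\kappa t$ whenever $|Y^w|<M^{-\kappa}|Y|$. So this event has probability at most $\kappa$, which is \eqref{eq:popular}.
\end{proof}

We now amplify the correlation by the sampling argument of Croot and Sisask \cite{CS}.

\begin{lem}\label{lem:duality}
Let $\delta,\eta,\tau\in(0,1)$ and let $M$ be sufficiently large in terms of them. Let $A,S\subseteq G$ be nonempty sets with $|\widehat\mu_A(y)|\ge\delta$ for all $y\in S$. Then there are a set $S'\subseteq S$ and a probability measure $\nu$ on $G$ such that $|S'|\ge M^{-5\tau}|S|$, $\|\nu\|_\infty\le M^{5\tau}/|A|$, and
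\begin{equation}\label{eq:duality}
\sum_{u\in G}\nu(u)\,\bigl|e(u(y-y')/M)-1\bigr|^2\le\eta\quad\text{for all }y,y'\in S'.
\end{equation}
\end{lem}

\begin{proof}
Suppose that there is a sequence of counterexamples with $M\to\infty$. Apply Lemma \ref{lem:regular}, which shrinks $S$ by a factor $M^{-o(1)}$, and then Lemma \ref{lem:extremal}. Fix an integer $m\ge16/(\eta\delta_1^2)$, and take the sets $X,Y$ corresponding to $\kappa:=\tau/(4m)$. The set
$$
U:=\{w\in G:|Y\cap(Y-w)|\ge M^{-\kappa}|Y|\}
$$
has at most $M^\kappa|Y|$ elements.

Choose $y_0,\ldots,y_m\in Y$ uniformly and independently. By \eqref{eq:popular}, with probability at least $3/4$ all the differences $y_i-y_0$ lie in $U$. Also,
\begin{equation}\label{eq:sample}
\E_{u\in X}\Bigl|\frac1m\sum_{i=1}^me(uy_i/M)-\widehat\mu_Y(u)\Bigr|^2\le\frac4m
\end{equation}
with probability at least $3/4$, since the left-hand side has mean at most $1/m$. By the pigeonhole principle, there are $z_1,\ldots,z_m\in U$ and $T\subseteq Y$, with
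$$
|T|\ge\frac{|Y|^{m+1}}{2|U|^m}\ge\tfrac12M^{-\tau/4}|Y|,
$$
such that \eqref{eq:sample} holds for $y_i=y_0+z_i$ whenever $y_0\in T$. Thus, for each $y_0\in T$, the function $u\mapsto e(-uy_0/M)\widehat\mu_Y(u)$ is within $2/\sqrt m$ of $u\mapsto\frac1m\sum_ie(uz_i/M)$ in $L^2(\mu_X)$. Therefore
$$
\E_{u\in X}|\widehat\mu_Y(u)|^2\,\bigl|e(u(y-y')/M)-1\bigr|^2\le\frac{16}m\le\eta\delta_1^2\quad\text{for all }y,y'\in T.
$$

Let $\nu$ be the probability measure on $X$ proportional to $|\widehat\mu_Y|^2$. Since $\E_{u\in X}|\widehat\mu_Y(u)|^2\ge\delta_1^2$, we have $\|\nu\|_\infty\le(\delta_1^2|X|)^{-1}\le M^{5\tau}/|A|$ for large $M$, and \eqref{eq:duality} holds on every translate of $T$. Finally, $|S-T|\le|S_{k+1}|\le M^{\beta+o(1)}$. So some translate of $T$ meets $S$ in a set $S'$ with
$$
|S'|\ge\frac{|S||T|}{|S-T|}\ge M^{-17\tau/4-o(1)}|S|.
$$
Hence the conclusion holds for all large $M$ in the subsequence, a contradiction.
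\end{proof}

It remains to cover $S'$ by a generalized progression. As in Chang's lemma \cite{Chang}, we use a maximal dissociated subset, whose size we bound by a Riesz product.

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
We may suppose that $\delta<1$. Let $\sigma$ be given by Theorem \ref{thm:fractions} for the parameter $\eps/4$. Put $\tau:=\min\{\sigma,\eps\}/100$, and fix an integer $H$ with $\log(H/10)\ge3/\tau$. Set $M:=\lceil x\rceil^2$ and regard $A$ as a subset of $G$. For large $x$, we have $Q\ge M^{\eps/4}$, $|A|\ge QM^{\eps/3}$, and $4Q^2<M$.

Let $W$ be the set of primes to be counted, which we may suppose nonempty. For $p\in W$, choose $1\le r_p<p$ with $|\widehat A(r_p/p)|>\delta$, and put $y_p:=\lfloor Mr_p/p\rfloor$. The fractions $r_p/p$ are $(4Q^2)^{-1}$-separated, so the $y_p$ are distinct. Also $|\widehat\mu_A(y_p)|\ge\delta-2\pi x/M\ge\delta/2$. Let $S'$ and $\nu$ be given by Lemma \ref{lem:duality} for $S:=\{y_p:p\in W\}$ and $\eta:=H^{-3}$.

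Fix $y^*\in S'$. Choose $v_1,\ldots,v_d\in S'-y^*$, with $d$ maximal, such that $c_1v_1+\cdots+c_dv_d\ne0$ in $G$ for all integers $|c_i|<H$, not all zero. Define
$$
\phi(t):=\frac12+\frac1{2H}\Bigl|\sum_{c=0}^{H-1}e(ct)\Bigr|^2.
$$
This is a trigonometric polynomial of degree less than $H$ with constant term $1$. Hence
$$
\sum_{u\in G}\prod_{i=1}^d\phi(uv_i/M)=M.
$$
We have $\phi\ge1/2$ everywhere, and $\phi(t)\ge H/5$ if $t$ is within $1/(2H)$ of an integer. For all other $t$ we have $|e(t)-1|\ge2/H$. So \eqref{eq:duality} gives
$$
\sum_{u\in G}\nu(u)\log\phi(uv_i/M)\ge\log\frac H5-\frac{\eta H^2}4\log H\ge\log\frac H{10}
$$
for each $i$. By Jensen's inequality,
$$
(H/10)^d\le\sum_{u\in G}\nu(u)\prod_{i=1}^d\phi(uv_i/M)\le M\|\nu\|_\infty.
$$
As $\|\nu\|_\infty\le1$, it follows that $d\le\tau n/3\le\sigma n$. Then $10^d\le M^\tau$, and consequently
$$
QH^d\le QM^{1+6\tau}/|A|\le M^{1-\eps/4}.
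$$

Identify the elements of $G$ with integers in $[0,M)$. By the maximality of $d$, each $y_p\in S'$ satisfies an equation in integers
$$
c_0(y_p-y^*)=c_1v_1+\cdots+c_dv_d+mM,\qquad 1\le c_0<H,\quad|c_i|<H.
$$
The values of $c_0$ and $m\bmod c_0$ are the same for at least $|S'|/H^2$ of these primes $p$. For them, \eqref{eq:near} holds with some $r\equiv r_p\bmod p$ and
$$
\beta_0:=\frac{y^*}M+\frac{m\bmod c_0}{c_0},\qquad\beta_i:=\frac{v_i}{c_0M}\quad(1\le i\le d).
$$
Theorem \ref{thm:fractions} now yields $|W|\le H^2M^{5\tau}\cdot QM^{-\sigma}\le Q^{1-\sigma/2}$ for large $x$.
\end{proof}

\section{Proof of Theorem \ref{thm:fractions}}\label{sec:fractions}

We use the determinant method of Bombieri and Pila \cite{BP}, with an auxiliary prime as in Heath-Brown's work \cite{HB}. The first lemma finds a nonzero determinant inside a single residue class of very large modulus. The rescaling in its proof is a variant of that of Barthe \cite{Barthe} and Forster \cite{Forster}; see \cite{BDWY} for a related use of scaling in the study of real linear codes. All implied constants in this section are absolute.

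\begin{lem}\label{lem:class}
There is an absolute constant $C_0$ with the following property. Let $\mathcal V$ be a space of real functions on a set $\Omega\subseteq\N\cap[1,N]$, of dimension $h\ge1$, such that each nonzero $f\in\mathcal V$ is nonzero at no fewer than $Z$ points. Suppose that
$$
L\ge\max\{2,\sqrt N\}\qquad\text{and}\qquad Z\ge C_0h^2L\log L.
$$
Then there are a prime $\ell\in(L,2L]$ and an integer $a$ such that no nonzero $f\in\mathcal V$ vanishes on $\Omega\cap(a+\ell\Z)$.
\end{lem}

\begin{proof}
For $w\in\Omega$, let $u_w\in\R^h$ be the vector of values at $w$ of a fixed basis of $\mathcal V$. These vectors still span $\R^h$ after fewer than $Z$ of them are removed. So we can greedily select $m\ge Z/h$ disjoint subsets of $\Omega$, each indexing a basis of $\R^h$. For $t\in(-\infty,0]^\Omega$, define
$$
\Sigma(t):=\sum_{w\in\Omega}\exp(t_w)\,u_wu_w^{\mathsf T}
\qquad\text{and}\qquad
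\Phi(t):=\log\det\Sigma(t)-\frac2m\sum_{w\in\Omega}t_w.
$$
There is a constant $c$, independent of $t$, such that $\log\det\Sigma(t)\ge c+\sum_{w\in I}t_w$ for each selected set $I$. Averaging over these sets gives $\Phi(t)\ge c+\frac1m\sum_w|t_w|$. Hence $\Phi$ attains its minimum at some point $t$, and there $\partial\Phi/\partial t_w\le0$ for all $w$. In terms of the vectors $v_w:=\exp(t_w/2)\,\Sigma(t)^{-1/2}u_w$, we obtain
$$
\sum_{w\in\Omega}v_wv_w^{\mathsf T}=\mathrm{Id}\qquad\text{and}\qquad|v_w|^2\le\frac2m.
$$
In particular, $\sum_w|v_w|^2=h$ and $\sum_w|v_w|^4\le2h/m$.

The large sieve inequality \cite{Mont} gives, for all real numbers $(\xi_w)_{w\in\Omega}$,
$$
\sum_{\ell\in\PP\cap(L,2L]}\ell\sum_{a\bmod\ell}\Bigl(\sum_{w\equiv a\bmod\ell}\xi_w-\frac1\ell\sum_w\xi_w\Bigr)^2\le(N+4L^2)\sum_w\xi_w^2.
$$
Apply it to each entry of the matrices $v_wv_w^{\mathsf T}$. Writing $T_{\ell,a}:=\sum_{w\equiv a\bmod\ell}v_wv_w^{\mathsf T}$, we get, in the Frobenius norm,
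$$
\sum_{\ell\in\PP\cap(L,2L]}\ell\sum_{a\bmod\ell}\bigl\|T_{\ell,a}-\ell^{-1}\mathrm{Id}\bigr\|^2\le\frac{10L^2h}m\le\frac{10L}{C_0\log L}.
$$
If the conclusion fails, then every $T_{\ell,a}$ is singular, so that $\|T_{\ell,a}-\ell^{-1}\mathrm{Id}\|\ge1/\ell$. The left-hand side is then at least $|\PP\cap(L,2L]|\gg L/\log L$. This is impossible if $C_0$ is large.
\end{proof}

For real functions $f_1,\ldots,f_h$ on a finite set $W$, define
$$
\Delta(f_1,\ldots,f_h):=\max_{w_1,\ldots,w_h\in W}\bigl|\det(f_i(w_s))_{1\le i,s\le h}\bigr|,
$$
with the value $1$ for the empty list. It is positive exactly when the functions are linearly independent, and it is at most $h!\prod_i\|f_i\|_\infty$.

The next lemma says that, up to the terms involving $E$, functions with denominator $p$ at the prime $p$ behave as if all the denominators were equal. Only the $h-g$ nonintegral functions cost a factor $Q$, whereas clearing denominators point by point would cost $Q^h$.

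\begin{lem}\label{lem:det}
Let $Q$ be sufficiently large, let $h,E\ge1$ and $0\le g\le h$ be integers, and suppose that $\max\{h,E,\log Q\}\le P\le Q^{1/20}$. Let $f_1,\ldots,f_h$ be functions on a set $W\subseteq\PP\cap[Q,2Q]$, every nontrivial real linear combination of which is nonzero at no fewer than $Q/P$ points. Suppose that, for all $p\in W$,
$$
f_i(p)\in\Z\quad(i\le g)\qquad\text{and}\qquad pf_i(p)\in\Z\quad(i>g).
$$
Then
$$
\log\Delta(f_1,\ldots,f_h)+\frac1E\log\Delta(f_1,\ldots,f_g)+(h-g)\log Q\ge-O(Eh\log P).
$$
\end{lem}

\begin{proof}
Let $\Omega$ be the set of integers $w=mp$, where $1\le m\le E+1$ and $p\in W$. These products are distinct and at most $N:=4PQ$. Extend each $f_i$ to $\Omega$ by $f_i(mp):=f_i(p)$, and let $\mathcal V$ be the span of the functions
$$
w^sf_i(w)\qquad(0\le s\le E,\ 1\le i\le h).
$$
A nonzero polynomial of degree at most $E$ cannot vanish at all of $p,2p,\ldots,(E+1)p$. Hence every nontrivial linear combination of these functions is nonzero at no fewer than $Q/P$ points of $\Omega$. Since $\dim\mathcal V\le2P^2$, Lemma \ref{lem:class} applies with $L:=Q/P^7$. It gives $\ell>L$ and $0\le a<\ell$ such that these functions remain linearly independent on $\Omega':=\Omega\cap(a+\ell\Z)$.

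On $\Omega'$, write $w=a+\ell z$, so that $z$ is an integer in $[0,P^9]$. The $Eh+g$ functions
$$
z^sf_i\quad(i\le g,\ 0\le s\le E)\qquad\text{and}\qquad z^swf_i\quad(i>g,\ 0\le s<E)
$$
are integer-valued and linearly independent on $\Omega'$. So their determinant at some $Eh+g$ points has absolute value at least $1$. For each $i\le g$, replace the factors $1,z,\ldots,z^E$ by $1,w,zw,\ldots,z^{E-1}w$. Each such change of basis is triangular with determinant $\ell^E$. The new determinant therefore has absolute value at least $\ell^{Eg}$, and its rows form the $E+1$ blocks
$$
(f_i)_{i\le g}\qquad\text{and}\qquad(z^swf_i)_{i\le h}\quad(0\le s<E).
$$
The Laplace expansion along these blocks gives
$$
\ell^{Eg}\le(E+1)^{(E+1)h}\,\Delta(f_1,\ldots,f_g)\Bigl((P^{9E}N)^h\,\Delta(f_1,\ldots,f_h)\Bigr)^E.
$$
Take logarithms, divide by $E$, and recall that $\ell>Q/P^7$ and $N=4PQ$.
\end{proof}

We shall apply Lemma \ref{lem:det} twice. The first application shows that multiplication by $r/p$ takes many polynomials in $c_1,\ldots,c_d$ to other such polynomials. Their values must then be divisible by $p$, and the second application shows that they are too small for this.

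\begin{proof}[Proof of Theorem \ref{thm:fractions}]
Let $K\ge100/\eps$ be an integer, sufficiently large in terms of $\eps$, and put
$$
E:=K^2,\qquad\sigma:=K^{-4},\qquad P:=M^{5\sigma},\qquad n:=\log M,\qquad q:=\log Q.
$$
Then $\max\{E,\log Q\}\le P\le Q^{1/20}$ for large $M$. We may suppose that $H\le M$ and that all the $\beta_i$ lie in $[0,1)$. Let $W$ be the set of primes to be counted, and assume for a contradiction that $|W|>QM^{-\sigma}$. For each $p\in W$, fix a solution $r(p),c_1(p),\ldots,c_d(p)$ of \eqref{eq:near}, and put $\theta(p):=r(p)/p$. Note that $|r(p)|\le2Q(dH+2)\le M^3$.

Let $R_i$ be the space of functions on $W$ given by real polynomials of degree at most $i$ in $c_1,\ldots,c_d$. The space $\mathcal U:=R_{d+1}+\theta R_{d+1}$ has dimension at most
$$
2\binom{2d+1}d\le2\cdot4^d\le M^{2\sigma}.
$$
If a nonzero function in $\mathcal U$ has support smaller than $QM^{-4\sigma}$, delete this support from $W$, and repeat. Each deletion lowers $\dim\mathcal U$, so at most $QM^{-2\sigma}$ primes are deleted. Thus we may suppose that $W\ne\emptyset$ and that
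\begin{equation}\label{eq:support}
\text{each nonzero function in $\mathcal U$ is nonzero at no fewer than $QM^{-4\sigma}$ points.}
\end{equation}

Put $h_i:=\dim R_i$, and let $j\ge1$ be the least integer with $h_j\le Kh_{j-1}$. Since $h_0=1$ and $h_{d+1}\le4^d$, we have $j\le d+1$. Writing $h:=h_{j-1}$, we have
\begin{equation}\label{eq:growth}
h_j\le Kh\qquad\text{and}\qquad h_0+\cdots+h_{j-2}\le2h/K.
\end{equation}
All the lists of functions below have length at most $\min\{2Kh,P\}$. So the error term of Lemma \ref{lem:det}, and the logarithms of the factorials arising from determinants, are $O(EKh\log P)=O(nh/K)$.

Order the monomials $c^\alpha$ by degree and then lexicographically. Call a monomial \emph{standard} if, as a function on $W$, it is not a linear combination of earlier ones. The set $\mathcal M_i$ of standard monomials of degree at most $i$ is a basis of $R_i$, and every divisor of a standard monomial is standard. Hence, for each $t\le d$ and $1\le s\le i$, at most $h_{i-s}$ elements of $\mathcal M_i$ are divisible by $c_t^s$. It follows that the degrees of the elements of $\mathcal M_i$ add up to at most $d(h_0+\cdots+h_{i-1})$. Since $d\log H\le n-q-\eps n$, we deduce from \eqref{eq:growth} that
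\begin{equation}\label{eq:cost}
\sum_{F\in\mathcal M_{j-1}}\log\|F\|_\infty\le\frac{2nh}K
\quad\text{and}\quad
\sum_{F\in\mathcal M_j}\log\|F\|_\infty\le h(n-q-\eps n)+\frac{2nh}K.
\end{equation}
All the terms in these sums are nonnegative.

Now define
$$
\mathcal I:=\{F\in R_{j-1}:\theta F\in R_j\}\qquad\text{and}\qquad g:=\dim\mathcal I.
$$
Choose $F_1,\ldots,F_{h-g}\in\mathcal M_{j-1}$ forming a basis of $R_{j-1}/\mathcal I$. The integer-valued functions in $\mathcal M_j$, followed by $\theta F_1,\ldots,\theta F_{h-g}$, are linearly independent. By \eqref{eq:support}, Lemma \ref{lem:det} applies to this list. Subtracting from $\theta F_i$ the element $(\beta_0+c_1\beta_1+\cdots+c_d\beta_d)F_i$ of $R_j$ does not change $\Delta$, and by \eqref{eq:near} it leaves a function bounded by $\|F_i\|_\infty/M$. So \eqref{eq:cost} gives
$$
\log\Delta(\mathcal M_j,\theta F_1,\ldots,\theta F_{h-g})\le h(n-q-\eps n)-(h-g)n+O(nh/K),
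$$
and also $\log\Delta(\mathcal M_j)\le O(nh)$. Therefore Lemma \ref{lem:det} yields
$$
0\le h(n-q-\eps n)-(h-g)(n-q)+O(nh/K)=g(n-q)-\eps nh+O(nh/K).
$$
As $K$ is large, we conclude that
\begin{equation}\label{eq:glarge}
g\ge\eps h/2.
\end{equation}

Next, we control the integral structure of $\mathcal I$. Let $\Lambda_i$ be the lattice with basis $\mathcal M_i$, and define
$$
\Lambda:=\{(F,F')\in\Lambda_{j-1}\times\Lambda_j:r(p)F(p)=pF'(p)\text{ for all }p\in W\}.
$$
This lattice has rank $g$. It is the integer kernel of an integer matrix with at most $2Kh$ columns and with entries bounded by $M^3H^{d+1}\le M^5$. Select a maximal independent set of rows. Up to sign, the maximal minors of a basis of the kernel are the complementary maximal minors of these rows, divided by their greatest common divisor, see \cite[Chapter I]{Schmidt}. So the maximal minors of a basis of $\Lambda$ are at most $(2Kh)!\,M^{10Kh}\le M^{12Kh}$ in absolute value.

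The projection $(F,F')\mapsto F$ is injective on $\Lambda$, and its image has some finite index $m$ in $\mathcal I\cap\Lambda_{j-1}$. Let $G_1,\ldots,G_g$ be a basis of $\mathcal I\cap\Lambda_{j-1}$. Up to sign, $m$ times any maximal minor of its coefficient matrix is a maximal minor of a basis of $\Lambda$. Hence $m$ and all the maximal minors of this coefficient matrix are at most $M^{12Kh}$ in absolute value. By the Cauchy--Binet formula and \eqref{eq:cost},
\begin{equation}\label{eq:height}
\log\Delta(G_1,\ldots,G_g)\le O(Knh).
\end{equation}

Remove from $W$ the primes dividing $m$. There are at most $12Kh/\eps\le\frac12QM^{-4\sigma}$ of them. So, by \eqref{eq:support}, each nonzero function in $R_{j-1}$ is nonzero at no fewer than $Q/P$ of the remaining primes. For each $i\le g$, the definition of $\Lambda$ shows that $p\mid m\,r(p)G_i(p)$. Thus $G_i(p)/p$ is an integer for every remaining $p$.

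Since $\mathcal I\cap\Lambda_{j-1}$ is a primitive sublattice, we can extend $G_1,\ldots,G_g$ to a basis $G_1,\ldots,G_h$ of $\Lambda_{j-1}$. Put $f_i(p):=G_i(p)/p$ on the remaining primes. A unimodular change of basis preserves $\Delta$, so \eqref{eq:cost} gives
$$
\log\Delta(f_1,\ldots,f_h)\le\log\Delta(\mathcal M_{j-1})-hq\le-hq+O(nh/K).
$$
By \eqref{eq:height}, we also have $E^{-1}\log\Delta(f_1,\ldots,f_g)\le O(nh/K)$. Lemma \ref{lem:det} now yields
$$
0\le-hq+(h-g)q+O(nh/K)=-gq+O(nh/K).
$$
On the other hand, \eqref{eq:glarge} and $q\ge\eps n$ give $gq\ge\eps^2nh/2$. This is a contradiction if $K$ is sufficiently large in terms of $\eps$.
\end{proof}

\end{document}
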